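\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\parskip=\medskipamount

\newcommand{\Out}{{\rm Out}}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\FF}{\mathcal{FF}}
\newcommand{\FZ}{\mathcal{FZ}}
\newcommand{\ZM}{\mathcal{FZ}^{\max}}
\newcommand{\Zm}{\mathcal{Z}^{\max}}
\newcommand{\cvb}{\overline{cv}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}
\title{Stability in $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a quasi-geodesic in $\Out(F_n)$, $n\geq 3$, is Morse if and only if it projects to a quasi-geodesic in the graph of maximally cyclic splittings. This determines the stable subgroups of $\Out(F_n)$ and gives an intrinsic characterization of its convex cocompact subgroups. We also show that every loxodromic element for the action on the cyclic splitting graph is WPD.
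\end{abstract}

\maketitle

\section{Introduction}

A quasi-geodesic $\gamma$ in a geodesic metric space is \emph{$M$-Morse}, for a function $M$, if every $C$-quasi-geodesic with endpoints on $\gamma$ stays within distance $M(C)$ of $\gamma$. A finitely generated subgroup $\Gamma$ of a finitely generated group is \emph{stable} if the geodesics of $\Gamma$ are uniformly Morse quasi-geodesics in the ambient group. In a mapping class group both properties can be read off from the curve graph. In particular, the stable subgroups are the convex cocompact ones \cite{DuT15}.

For the outer automorphism group $\Out(F_n)$ of a free group of rank $n\geq 3$, Hamenst\"adt and Hensel \cite{HH18} proved a counterpart in Outer space. A coarse geodesic in the thick part is strongly Morse for the Lipschitz metric exactly when its shadow in the free factor graph $\FF$ is a quasi-geodesic. They call a subgroup \emph{convex cocompact} if its orbit map to $\FF$ is a quasi-isometric embedding, and they characterize these subgroups by their action on Outer space.

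Our first goal is to characterize the Morse quasi-geodesics of the group $\Out(F_n)$ itself, with a word metric. The free factor graph misses some of them. We replace it by the graph $\ZM$ whose vertices are the one-edge splittings of $F_n$ over a trivial or maximal cyclic subgroup, two splittings being adjacent if they have a common refinement. This graph is hyperbolic \cite{Man14,Hor16}. Let $\Upsilon:\Out(F_n)\to\ZM$ be an orbit map.

\begin{theorem}\label{main}
For a $K$-quasi-geodesic $\gamma$ in $\Out(F_n)$, $n\geq 3$, the following are equivalent.
\begin{enumerate}
\item $\Upsilon\circ\gamma$ is a uniform quasi-geodesic in $\ZM$.
\item $\gamma$ is uniformly Morse.
\end{enumerate}
\end{theorem}

Here uniformity means that each of the quasi-geodesic constant in (1) and the function $M$ in (2) can be chosen in terms of the other and of $K$. The domain of $\gamma$ may be any interval.

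In the language of Russell, Spriano and Tran, Theorem \ref{main} says that $\Out(F_n)$ is \emph{Morse detectable}. This answers the part of \cite[Question 4.22]{RST22} which concerns the group. By \cite[Theorem 4.18]{RST22}, it follows that $\Out(F_n)$ has the Morse local-to-global property.

Our second goal is to describe subgroups.

\begin{theorem}\label{subgroups}
Let $\Gamma<\Out(F_n)$ be finitely generated, $n\geq 3$.
\begin{enumerate}
\item $\Gamma$ is stable if and only if its orbit map to $\ZM$ is a quasi-isometric embedding.
\item $\Gamma$ is convex cocompact if and only if it is stable and all its elements of infinite order are fully irreducible.
\end{enumerate}
\end{theorem}

A loxodromic isometry $\phi$ is \emph{WPD} if for every point $o$ and every $r$ there is some $N$ such that only finitely many group elements move both $o$ and $\phi^No$ by at most $r$. Let $\FZ$ be the analog of $\ZM$ in which all cyclic edge groups are allowed. The assertion about $\FZ$ in the next theorem was conjectured by Gupta and Wigglesworth \cite[Conjecture 1.5]{GW19}.

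\begin{theorem}\label{wpd}
For $n\geq 3$, every loxodromic element for the action of $\Out(F_n)$ on $\ZM$ or on $\FZ$ is WPD for that action. An element of infinite order is Morse if and only if it is loxodromic on $\ZM$.
\end{theorem}

The constants in our proofs are not effective, and we do not decide whether the action on $\ZM$ is acylindrical.

The closest earlier results are the following. Dowdall and Taylor \cite{DT19} characterized the strongly contracting geodesics in Outer space by their shadows in $\FF$. Aougab, Durham and Taylor \cite{ADT17} proved that convex cocompact subgroups are stable. They also record an announcement by Hamenst\"adt of a characterization of stable subgroups, according to which the converse fails; we know of no written account of it. Fully irreducible elements are WPD on $\FF$ \cite{BF14}. Gupta and Wigglesworth \cite{GW19} described the loxodromic elements of $\FZ$ and $\ZM$ by their laminations, and showed that those of $\FZ$ have virtually cyclic centralizers.

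We rely on the combing of surgery paths \cite{Hat95,HV96,HiH17}, on Horbez's description of the boundary of $\ZM$ \cite{Hor16}, and on the unique duality theorem of Guirardel and Horbez \cite{GH19}. The canonical splittings in Section \ref{twists} are modeled on those in \cite{GH21}. Lemma \ref{fill} adapts an argument of Reynolds \cite{Rey11}, and the passage from WPD to the Morse property follows Sisto \cite{Sis16}.

\noindent{\bf Organization:}
Section \ref{tools} contains the background. In Section \ref{shadows} we show that Morse geodesics project to quasi-geodesics in the free splitting graph. Section \ref{twists} improves this to $\ZM$, which gives $(2)\Rightarrow(1)$ in Theorem \ref{main}. Section \ref{ends} studies the laminations at the endpoints of a quasi-geodesic, and Section \ref{proper} uses them to prove $(1)\Rightarrow(2)$. Theorems \ref{subgroups} and \ref{wpd} are deduced in Section \ref{groups}, and Section \ref{examples} gives examples.

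\section{Geometric tools}\label{tools}

Write $F=F_n$ and $G=\Out(F)$, and fix a finite generating set of $G$. The bi-infinite edge paths $\gamma:\mathbb Z\to G$ with $\gamma(0)=1$ form a compact space. It carries the \emph{shift} $\sigma\gamma(t)=\gamma(1)^{-1}\gamma(t+1)$.

\subsection{Morse geodesics}

In this subsection we work in a connected locally finite graph on which $G$ acts properly and cocompactly. We use the following standard facts \cite{Cor17,ACGH17}.
\begin{enumerate}
\item[(M1)] The Morse property is invariant under quasi-isometries. A geodesic joining two points of an $M$-Morse quasi-geodesic is Morse, with uniform constants.
\item[(M2)] If two sides of a geodesic triangle are $M$-Morse, then the third side is Morse and the triangle is thin, with constants depending only on $M$.
\item[(M3)] There is $R=R(M)$ with this property. If the endpoints of a geodesic $\beta$ are $D$-close to those of an $M$-Morse geodesic $\gamma$, then $\gamma$ lies in the $R$-neighborhood of $\beta$, except for end segments of length bounded in terms of $M$ and $D$.
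\item[(M4)] For $\epsilon>0$ there is $A=A(M,\epsilon)$ with this property. If $\gamma$ is an $M$-Morse geodesic and $d(x,y)\leq d(x,\gamma)$, then the nearest point projections of $x,y$ to $\gamma$ are at most $\epsilon d(x,\gamma)+A$ apart.
\end{enumerate}

\begin{lemma}\label{commute}
For every $M$ there is $R$, and for every $M,D$ there is $N$, such that the following holds. Let $\gamma$ be an $M$-Morse geodesic with domain $[0,L]$, where $L\geq N$. Let $a,b\in G$ commute, and assume that $a$ moves $\gamma(0)$ and $b$ moves $\gamma(L)$ by at most $D$. Then $a\gamma$ passes within distance $R$ of $\gamma(L/3)$, or $b\gamma$ passes within distance $R$ of $\gamma(2L/3)$.
\end{lemma}
\begin{proof}
Put $p_0=\gamma(0)$, $p_1=a\gamma(L)$, $p_2=b\gamma(0)$, $p_3=\gamma(L)$. Since $ab=ba$, the sides of the quadrilateral $p_0p_1p_2p_3$ have endpoints $D$-close to those of $a\gamma$, $ab\gamma$, $b\gamma$, $\gamma$ respectively. By (M2), all triangles on these four points are thin, with constants depending on $M,D$. The four point inequality gives
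\[d(p_0,p_2)+d(p_1,p_3)\leq 2L+2\delta,\qquad \delta=\delta(M,D).\]
Suppose that $d(p_1,p_3)\leq L+\delta$. Then the Gromov product of $p_1,p_3$ at $p_0$ is at least $L/2-\delta-D$. For large $L$, the distance from $\gamma(2L/5)$ to $a\gamma$ is therefore bounded in terms of $M,D$. Apply (M3) to $\gamma[0,2L/5]$. The case $d(p_0,p_2)\leq L+\delta$ is symmetric.
\end{proof}

\subsection{Splittings}

A \emph{splitting} is a nontrivial minimal action of $F$ on a simplicial tree. It is a \emph{$\Zm$-splitting} if its edge stabilizers are trivial or maximal cyclic. Let $\FS$ be the free splitting graph. There are coarsely equivariant, coarsely Lipschitz maps of hyperbolic graphs
\begin{equation}\label{chain}
\FS\to\ZM\to\FZ\to\FF .
\end{equation}
Folding paths are uniform unparametrized quasi-geodesics in all four graphs, so these maps take geodesics to within uniformly bounded Hausdorff distance of geodesics \cite{HM13a,BF14,KR14,Man14,Hor16}. The image of a path in $G$ under an orbit map to one of these graphs is its \emph{shadow}. By default, shadows are taken in $\ZM$.

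\begin{lemma}\label{progress}
For every $K$ there is $R$ with the following property. Let $\gamma$ be an edge path whose shadow in one of the graphs \eqref{chain} is a $K$-quasi-geodesic, and let $X$ be a later graph. If no subpath of length $N$ has a shadow of diameter at most $R$ in $X$, then the shadow of $\gamma$ in $X$ is a quasi-geodesic with constants depending only on $K,N$.
\end{lemma}
\begin{proof}
Let $\ell(s,t)$ be the distance in $X$ between the shadows of $\gamma(s),\gamma(t)$. There is $c=c(K)$ with $\ell(s,u)\geq\ell(s,t)+\ell(t,u)-c$ for $s\leq t\leq u$. With $R=3c+1$ we obtain $\ell(s,s+N)\geq c+1$, and hence $\ell(s,s+kN)\geq k$.
\end{proof}

A \emph{twist pair} is a pair $(H_1,H_2)$ of commuting subgroups of $G$, each of which contains an element of infinite order fixing a free splitting. A one-edge $\Zm$-splitting $S$ determines a twist pair, canonically up to order, as follows.
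\begin{itemize}
\item If the edge group is nontrivial, both groups are generated by the Dehn twist. This twist fixes a free splitting, because $S$ is obtained from a free splitting by an edge fold \cite{Swa86}.
\item If $S$ is free and has a vertex group $A$ of rank $n-1$, write $F=A*\langle t\rangle$. The two groups fix $A$ and consist of the maps $t\mapsto at$ and $t\mapsto ta$ respectively, for $a\in A$.
\item Otherwise $S$ is a free product $A_1*A_2$ of nonabelian groups. The group $H_i$ conjugates $A_i$ by its own elements and fixes the other factor.
\end{itemize}
If $S$ is a free splitting, then $H_1,H_2$ are nonabelian free groups.

\subsection{Trees and laminations}

Let $\cvb$ be the space of very small $F$-trees, that is, the closure of unprojectivized Outer space $cv$. Its projectivization is compact. Translation length is denoted by $\|u\|_T$, and $G$ acts by $\|u\|_{gT}=\|g^{-1}u\|_T$. Fix a basis $x_1,\dots,x_n$ of $F$, with Cayley tree $\TT$.

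A tree \emph{collapses} onto another if there is an equivariant alignment preserving surjection from the first to the second. Trees $T,T'$ are \emph{compatible} if some tree collapses onto both. This is a closed condition, and in this case the tree $T+T'$ with length function $\|\cdot\|_T+\|\cdot\|_{T'}$ is a common refinement \cite[Appendix A]{GL17}. A tree is \emph{mixing} if every arc is covered by finitely many translates of any given arc. Arcs are always nondegenerate.

A \emph{transverse covering} of $T$ is an invariant family $\cY$ of nondegenerate closed subtrees, any two meeting in at most a point, such that every arc is covered by finitely many of them. Its \emph{skeleton} is a minimal bipartite simplicial tree \cite{Gui04}. The vertices are the members $Y\in\cY$ and the points $x$ lying in at least two members, and the edges are the pairs $(Y,x)$ with $x\in Y$.

The following facts hold for very small actions of any nonabelian free group of finite rank.
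\begin{enumerate}
\item[(T1)] Point stabilizers are finitely generated and form finitely many conjugacy classes \cite{GL95}. They are all elliptic in some one-edge $\Zm$-splitting \cite{BF95,Gui98}. A tree without dense orbits collapses onto a $\Zm$-splitting, and a tree which is not simplicial contains a nondegenerate subtree on which a finitely generated subgroup acts with dense orbits \cite{Lev94}.
\item[(T2)] If $T$ has dense orbits, then its arc stabilizers are trivial. For every $\epsilon>0$ there are a basis $y_1,\dots,y_n$ and $p\in T$ with $\sum d(p,y_ap)<\epsilon$ \cite{LL03}. In any very small tree, this inequality implies that the orbit map at $p$ from the Cayley tree of the basis has backtracking at most $\epsilon$ \cite{GJLL98}.
\item[(T3)] If $T$ has dense orbits, its cone of invariant nonatomic length measures is spanned by finitely many ergodic measures \cite[Corollary 5.4]{Gui00}. Every collapse of $T$ has dense orbits and is given by such a measure.
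\end{enumerate}
By (T2), a tree with dense orbits is covered by the translates of a finite subtree of arbitrarily small total length. Consequently,
\begin{equation}\label{recur}
\text{for almost every point $x$ of an arc $I$, the set $Fx\cap I$ is infinite.}
\end{equation}

A \emph{lamination} is a closed $F$-invariant set of lines in $\TT$, called its leaves. A line is \emph{carried} by a finitely generated subgroup $B$ if its endpoints lie in the boundary of a conjugate of $B$. The \emph{dual lamination} $L(T)$ is the intersection, over $\epsilon>0$, of the closures of the sets of axes of elements $u\neq1$ with $\|u\|_T<\epsilon$.
\begin{enumerate}
\item[(T4)] Let $T$ have dense orbits. Orbit maps extend continuously to a map $Q$ from $\partial F$ to the observers' compactification of $T$. A line is a leaf of $L(T)$ if and only if its endpoints have the same image, and leaves have bounded image in $T$ \cite{LL03,CHL07}. In particular, a leaf joining the boundaries of the stabilizers of $x$ and $y$ forces $x=y$. If $T$ collapses onto $T'$, then $L(T)\subset L(T')$.
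\end{enumerate}

\begin{lemma}\label{usc}
Let $T_i\to T$ in $\cvb$, where $T$ has dense orbits, and let $u_i\neq1$ satisfy $\|u_i\|_{T_i}\to0$. Then every limit of the axes of the $u_i$ is a leaf of $L(T)$.
\end{lemma}
\begin{proof}
Choose a basis and $p\in T$ as in (T2), and points $p_i\in T_i$ approximating $p$. Write the limit line in this basis, and let $w$ be a subword. For large $i$, it is a prefix of the $|w|$-th power of a cyclically reduced conjugate of $u_i^{\pm1}$. Bounded backtracking gives $d(p_i,wp_i)\leq |w|\,\|u_i\|_{T_i}+3\epsilon$, so $d(p,wp)\leq3\epsilon$. After appending at most one letter, $w$ becomes cyclically reduced and has translation length at most $4\epsilon$. Since $w$ and $\epsilon$ are arbitrary, the line lies in $L(T)$.
\end{proof}

A tree in $\cvb$ is \emph{averse} if it is not compatible with any tree in $\cvb$ that is compatible with a $\Zm$-splitting. The following results are due to Horbez \cite{Hor16}.
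\begin{enumerate}
\item[(H1)] Each averse tree \emph{represents} a point of $\partial\ZM$, and each point is represented. If $T_i\in cv$ converge projectively to $T$, then one-edge collapses of the $T_i$ converge to $\xi\in\partial\ZM$ if and only if $T$ is averse and represents $\xi$. By a diagonal argument, the same holds for a sequence of averse trees and the points they represent.
\item[(H2)] The trees representing $\xi$ have dense orbits, and all of them collapse onto a mixing tree $T_\xi$ representing $\xi$. This tree is unique up to alignment preserving bijection. Compatible averse trees represent the same point.
\item[(H3)] A tree which is not averse collapses onto a tree compatible with a $\Zm$-splitting. A mixing tree compatible with no $\Zm$-splitting is averse.
\end{enumerate}

\section{Morse geodesics and their shadows}\label{shadows}

In this section we prove that a Morse geodesic makes linear progress in the free splitting graph. The main step is to show that a bounded subset of $\FS$ has sublinear projection to the geodesic.

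We use the sphere model of $\FS$. Its vertices are the sphere systems in $\#_nS^1\times S^2$, and its edges are given by inclusion. The systems with simply connected complementary components span the spine $\cK$ of Outer space, on which $G$ acts properly and cocompactly. In this section $d$ denotes the path metric of $\cK$.

For sphere systems $x,S$, write $x\rightsquigarrow_Sx'$ if $x'$ arises from $x$ by a finite, possibly empty, sequence of surgeries along innermost discs of $S$, each performed in normal form. If $x$ is disjoint from $S$, then necessarily $x'=x$. We need two facts.
\begin{enumerate}
\item[(S1)] Every $x$ admits a \emph{surgery path} towards $S$, ending at a system disjoint from $S$. Surgery preserves $\cK$, and one surgery moves a vertex of $\cK$ by at most two \cite{Hat95,HV96}. Surgery paths are uniform unparametrized quasi-geodesics in $\FS$ \cite[Theorem 1.2]{HiH17}.
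\item[(S2)] If $x_0,\dots,x_k$ is an edge path in $\FS$ and $x_0\rightsquigarrow_Sx_0'$, then there are systems $x_i'$ with $x_i\rightsquigarrow_Sx_i'$ such that consecutive $x_i'$ are equal or adjacent \cite[Section 4]{HiH17}.
\end{enumerate}
Apply (S2) to a geodesic in $\cK$. For $x,y\in\cK$ we obtain
\begin{equation}\label{comb}
x\rightsquigarrow_Sx'\ \Longrightarrow\ y\rightsquigarrow_Sy'\text{ for some $y'$ with }d(x',y')\leq d(x,y).
\end{equation}
Taking $S=y$ shows that a surgery path from $x$ towards $y$ stays within distance $d(x,y)$ of $y$, however long it may be.

Let $\gamma$ be an $M$-Morse geodesic in $\cK$. Put $h(x)=d(x,\gamma)$. Choose a nearest point on $\gamma$ for each vertex, and let $d_\gamma(x,y)$ be the distance between the points chosen for $x$ and $y$. Then
\begin{equation}\label{absorb}
d(x,y)\leq h(x)+h(y)+d_\gamma(x,y).
\end{equation}

\begin{lemma}\label{base}
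For every $\epsilon>0$ there is $A=A(M,\epsilon)$ such that
\[d_\gamma(x,y)\leq\epsilon(h(x)+h(y))+A\]
whenever $x,y\in\cK$ are disjoint from a common essential sphere $s$.
\end{lemma}
\begin{proof}
Let $\cK_s\subset\cK$ be the set of systems containing $s$. We first show that for every $D$, the set of points of $\gamma$ within distance $D$ of $\cK_s$ has diameter at most some $N(M,D)$.

Let $\gamma(0),\gamma(L)$ be two such points, and let $(H_1,H_2)$ be the twist pair of $s$. Up to the action of $G$, there are only finitely many pairs consisting of a sphere $s$ and a vertex $D$-close to $\cK_s$. So there is $c=c(D)$ such that for all $m$, at least $2^m$ elements of $H_1$ move $\gamma(0)$ by at most $cm$. The same holds for $H_2$ and $\gamma(L)$. Suppose that $L$ is large in terms of $m$. By Lemma \ref{commute} and symmetry, we may assume that each of these elements $a\in H_1$ maps some $\gamma(t)$ into the $R$-ball about $\gamma(L/3)$. Then $|t-L/3|\leq R+cm$, and for each $t$ there are boundedly many such $a$. For suitable $m=m(M,D)$ this is impossible.

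The stabilizer of $s$ acts cocompactly on $\cK_s$ and is undistorted in $G$ \cite{HM13b}. Hence, for a universal constant $C$, there is a path $\beta$ from $x$ to $y$ of length $\ell\leq Cd(x,y)+C$ in the $C$-neighborhood of $\cK_s$. Given $\eta>0$, use (M4) to choose $D\geq1$ such that $d_\gamma(w,w')\leq\eta h(w)$ whenever $h(w)>D$ and $d(w,w')\leq h(w)$.

Follow $\beta$ from $x$ to its first vertex $z$ with $h(z)\leq D$, or to $z=y$ if there is none. Cut this subpath successively into pieces, a piece which starts at $w$ having length $h(w)$, except that the last piece may be shorter. This gives $d_\gamma(x,z)\leq\eta(2\ell+h(x))$. Argue in the same way from $y$. Together with the first part of the proof, we get
\[d_\gamma(x,y)\leq\eta(4\ell+h(x)+h(y))+N(M,D+C).\]
Now use \eqref{absorb} and take $\eta$ small.
\end{proof}

\begin{lemma}\label{balls}
For every $r\geq0$ and $\epsilon>0$ there is $A=A(M,r,\epsilon)$ such that
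\[d_\gamma(x,y)\leq\epsilon(h(x)+h(y))+A\]
whenever $x,y\in\cK$ lie in a ball of radius $r$ in $\FS$.
\end{lemma}
\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Let $S$ be the center of the ball. Choose $S_1$ equal or adjacent to $S$ with $d_{\FS}(x,S_1)\leq r-1$. Since $S_1$ is disjoint from $S$, it is unchanged by surgery. By (S2), every $x'$ with $x\rightsquigarrow_Sx'$ also lies in the ball of radius $r-1$ about $S_1$. So the induction hypothesis applies to $x,x'$. Likewise it applies to $y,y'$ whenever $y\rightsquigarrow_Sy'$.

Fix $\eta>0$ and put $L=h(x)+h(y)+d(x,y)+1$. Below, $A$ denotes constants depending only on $M,r,\eta$. Choose surgery paths from $x$ and from $y$ towards $S$.

Suppose that one of them, say the one from $x$, contains a vertex with $h\geq L$. Let $x'$ be the first such vertex, so that $h(x')\leq L+2$. Choose $y'$ by \eqref{comb}. Then $d(x',y')\leq h(x')$, and (M4) gives $d_\gamma(x',y')\leq 3\eta L+A$.

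Otherwise let $x',y'$ be the endpoints of the two paths. They are disjoint from $S$ and satisfy $h<L$, so Lemma \ref{base} gives the same bound.

In both cases $h(x'),h(y')\leq4L$. By induction, $d_\gamma(x,x')$ and $d_\gamma(y,y')$ are at most $5\eta L+A$. Thus $d_\gamma(x,y)\leq13\eta L+A$. Use \eqref{absorb} and take $\eta$ small.
\end{proof}

\begin{proposition}\label{fs}
The shadow in $\FS$ of an $M$-Morse geodesic is a quasi-geodesic with constants depending only on $M$.
\end{proposition}
\begin{proof}
By (M1), it suffices to consider an $M$-Morse geodesic $\gamma:[0,L]\to\cK$ and to bound $L$ linearly in terms of $\ell=d_{\FS}(\gamma(0),\gamma(L))$. Let $\zeta:[0,\ell]\to\FS$ be a geodesic with the same endpoints, and let $p:\FS\to[0,\ell]$ be a nearest point projection. By hyperbolicity, there is a universal $c$ with two properties. The map $p$ changes by at most $c$ along an edge. If $p(x)+c\leq u\leq p(y)-c$, then every geodesic from $x$ to $y$ passes within distance $c$ of $\zeta(u)$.

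Put $m=\max\{1,\lfloor\ell/3c\rfloor\}$. For $0\leq j\leq\lfloor\ell/3c\rfloor$, let $t_j$ be the first time with $p(\gamma(t_j))\geq3cj$. By (S1), for $0<j<m$ a surgery path from $\gamma(t_{j-1})$ towards $\gamma(t_{j+1})$ contains a vertex $z_j$ uniformly close to $\zeta(3cj)$ in $\FS$. By the remark after \eqref{comb},
\[h(z_j)\leq t_{j+1}-t_{j-1}.\]
Put $z_0=\gamma(0)$ and $z_m=\gamma(L)$. Then $\sum h(z_j)\leq2L$, and consecutive $z_j$ are uniformly close in $\FS$. Lemma \ref{balls} with $\epsilon=1/8$ gives
\[L=d_\gamma(z_0,z_m)\leq\sum_{j<m}d_\gamma(z_j,z_{j+1})\leq L/2+Am.\]
Hence $L\leq 2Am$.
\end{proof}

\section{Commuting twists}\label{twists}

We now show that a Morse geodesic cannot spend a long time in a bounded subset of $\ZM$. We attach finitely many twist pairs to each tree which is not averse, and use recurrence to bring them close to the geodesic.

For $T\in\cvb$ let $\cS(T)$ be the set of one-edge $\Zm$-splittings compatible with $T$. Let $\cS_0(T)$ consist of those members of $\cS(T)$ which are compatible with all the others. The set $\cS_0(T)$ is finite by accessibility \cite{BF91}. If $T$ does not have dense orbits, then $T$ collapses onto a one-edge $\Zm$-splitting, and this splitting lies in $\cS_0(T)$.

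Suppose that $T$ has dense orbits and $S\in\cS(T)$. For a vertex $v$ of $S$, let $Y_v\subset T$ be the image of the preimage of $v$ in $T+S$. The preimage of an open edge maps to a point of $T$. Otherwise we would find an arc in $T$ which overlaps only its translates under a cyclic group, contrary to \eqref{recur}. Thus the nondegenerate $Y_v$ form a transverse covering $\cY_S$ of $T$, and the stabilizer of such a $Y_v$ is the vertex group of $v$.

Let $\cV_1(T)$ be the set of subgroups which are maximal among finitely generated subgroups that are elliptic in every $S\in\cS(T)$ but not in $T$. Let $\cV_2(T)$ be the set of nontrivial point stabilizers of $T$.

\begin{lemma}\label{canonical}
If $\cS(T)\neq\emptyset$ and $\cS_0(T)=\emptyset$, then $T$ has a transverse covering $\cY$ such that the stabilizers of its members are the groups in $\cV_1(T)$, and all edge groups of its skeleton are nonabelian.
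\end{lemma}
\begin{proof}
The tree $T$ has dense orbits. Enumerate $\cS(T)$ as $S_1,S_2,\dots$. Let $\cY_k$ be the common refinement of $\cY_{S_1},\dots,\cY_{S_k}$, which consists of the nondegenerate intersections of their members. Distinct orbits in $\cY_k$ support mutually singular length measures. By (T3), the number of orbits is therefore constant for large $k$.

For each orbit choose nested members $Y_k\in\cY_k$, with stabilizers $P_k$. Each $P_k$ is an intersection of finitely many vertex groups of one-edge $\Zm$-splittings, so it is finitely generated. Such a vertex group is the fixed subgroup of an automorphism: use the Dehn twist if the edge group is cyclic, and invert a basis of a complementary free factor if it is trivial. Chains of intersections of fixed subgroups have bounded length \cite{MV04}, so $P_k=P_{k+1}$ for large $k$. The members of $\cY_{k+1}$ contained in $Y_k$ lie in one $F$-orbit, hence in one $P_k$-orbit. It follows that $Y_k=Y_{k+1}$. Let $\cY$ be the eventual value of $\cY_k$.

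The stabilizer of $Y\in\cY$ is elliptic in every $S\in\cS(T)$. It is not elliptic in $T$, since otherwise a short arc in $Y$ away from its fixed point would violate \eqref{recur}. Conversely, suppose that a finitely generated group is elliptic in every $S\in\cS(T)$ but not in $T$. Its minimal subtree lies in one member of each $\cY_S$, hence in one member of $\cY$, and the group stabilizes this member. This identifies $\cV_1(T)$.

The groups in $\cV_1(T)$ and $\cV_2(T)$ are closed under taking roots, and so are the edge groups of the skeleton. Suppose that an edge $e=(Y,x)$ has abelian stabilizer. Collapsing the other orbits of edges gives a one-edge $\Zm$-splitting $S_e$. For any $S\in\cS(T)$, the subtree $Y$ lifts to the preimage of a vertex of $S$ in $T+S$. At the lift of $x$, equivariantly insert an edge separating the directions into $Y$ from all other directions. The resulting tree collapses onto $T$, $S$ and $S_e$. Hence $S_e\in\cS_0(T)$, a contradiction.
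\end{proof}

\begin{lemma}\label{pairs}
To each tree $T\in\cvb$ which is not averse, one can assign a finite nonempty set $\cP(T)$ of twist pairs, equivariantly and invariantly under scaling. Only countably many pairs occur, and the set of trees to which a given pair is assigned is analytic.
\end{lemma}
\begin{proof}
If $\cS_0(T)\neq\emptyset$, let $\cP(T)$ consist of the twist pairs of its members, in both orders.

Next suppose that $T$ is as in Lemma \ref{canonical}, with skeleton $U$. Consider the outer automorphisms preserving both $\cV_1(T)$ and $\cV_2(T)$. Let $H_1$ consist of those which restrict to a conjugation on each group in $\cV_2(T)$. Define $H_2$ in the same way with $\cV_1(T)$. An automorphism representing an element of $H_1\cap H_2$ is a conjugation on each vertex group of $U$. The conjugating elements agree at adjacent vertices, since the edge groups are nonabelian, so the automorphism is inner. As $H_1,H_2$ normalize each other and intersect trivially, they commute.

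By (T1), a group $P\in\cV_1(T)$ has a one-edge $\Zm$-splitting in which all its point stabilizers in $T$ are elliptic. Use it to refine $U$ at the vertex fixed by $P$. Consider the twist about the new edge. If the new edge group is trivial, twist by a nontrivial element of a nonabelian vertex group at one of its ends; such a vertex group exists because the edge groups of $U$ are nonabelian. This twist has infinite order, fixes a free splitting and lies in $H_1$.

Now take $S\in\cS(T)$. If all vertex groups of $U$ were elliptic in $S$, they would fix the same vertex, because the edge groups of $U$ are nonabelian. This is impossible, since they generate a nontrivial normal subgroup. So some vertex group of $U$ belonging to $\cV_2(T)$ acts nontrivially on $S$. Its incident edge groups are elliptic in $S$, since they lie in members of $\cV_1(T)$. Refining $U$ at this vertex gives in the same way a twist in $H_2$. Thus $(H_1,H_2)$ is a twist pair, and we let $\cP(T)=\{(H_1,H_2)\}$.

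So far, $\cP(T)$ is a Borel function of $\cS(T)$ and of the set of elliptic elements of $T$, and both of these depend on $T$ in a Borel way. It takes countably many values, since $\cV_1(T),\cV_2(T)$ are finite unions of conjugacy classes of finitely generated subgroups.

Finally, let $T$ be not averse with $\cS(T)=\emptyset$. Then $T$ has dense orbits. Let $\cP(T)$ be the union of the sets $\cP(T')$ over all collapses $T'$ of $T$ with $\cS(T')\neq\emptyset$. It is nonempty by (H3). It is finite by (T3), since measures with the same ergodic components define trees with the same $\cS(T')$ and the same elliptic elements.

It remains to check that collapsing is a Borel relation between trees with dense orbits. We claim that $T$ collapses onto $T'$ if and only if they are compatible and every elliptic element of $T$ is elliptic in $T'$. Assume the latter, and suppose that the preimage in $T+T'$ of some $x\in T$ is nondegenerate. Its image in $T'$ contains an arc which overlaps only its translates under the stabilizer of $x$. This stabilizer is elliptic in $T'$, which contradicts \eqref{recur}. So $T+T'\to T$ is bijective, and $T$ collapses onto $T'$. The converse is clear.
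\end{proof}

\begin{proposition}\label{unbounded}
For all $M,R$ there is $N$ such that no $M$-Morse geodesic of length $N$ in $G$ has a shadow of diameter at most $R$ in $\ZM$.
\end{proposition}
\begin{proof}
Otherwise, taking limits, we find a nonempty compact shift invariant set $\Omega$ of bi-infinite geodesics whose finite subsegments are uniformly Morse and whose shadows have diameter at most $R$. Let $Z$ be the closure of the set of pairs $(\gamma,[\gamma(t)\TT])$, for $\gamma\in\Omega$ and $t\in\mathbb Z$, in the product of $\Omega$ with the projectivization of $\cvb$. By (H1), no tree occurring in $Z$ is averse.

The homeomorphism $(\gamma,[T])\mapsto(\sigma\gamma,[\gamma(1)^{-1}T])$ of the compact space $Z$ preserves a probability measure. By Lemma \ref{pairs}, some twist pair $(H_1,H_2)$ belongs to $\cP(T)$ on a set of positive measure. Poincar\'e recurrence gives $(\gamma,[T])\in Z$ such that
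\[\gamma(t)(H_1,H_2)\gamma(t)^{-1}\in\cP(T)\]
for infinitely many $t\geq0$. As $\cP(T)$ is finite, there are times $s<u$, with $u-s$ arbitrarily large, at which these conjugate pairs coincide.

Let $\tau_i\in H_i$ have infinite order and fix a free splitting. The elements $a_j=\gamma(s)\tau_1^j\gamma(s)^{-1}$ commute with the elements $b_j=\gamma(u)\tau_2^j\gamma(u)^{-1}$. Given $k$, choose $u-s$ so large that Lemma \ref{commute} applies to all $a_i,b_j$ with $1\leq i,j\leq k$. By symmetry, we may assume that each of $a_1,\dots,a_k$ maps some $\gamma(t)$, $t\in[s,u]$, into a fixed ball of uniformly bounded radius centered on $\gamma[s,u]$.

All $a_j$ move the shadow of $\gamma(s)$ in $\FS$ by a uniformly bounded amount. So the distance between the shadows of $\gamma(s)$ and $\gamma(t)$ in $\FS$ is determined up to a bounded error. By Proposition \ref{fs} and hyperbolicity, $t$ then lies in an interval of bounded length. These bounds are independent of $k,s,u$. Hence $k$ is bounded, a contradiction.
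\end{proof}

Propositions \ref{fs} and \ref{unbounded}, Lemma \ref{progress} and (M1) prove the implication $(2)\Rightarrow(1)$ of Theorem \ref{main}.

\section{The endpoints of a quasi-geodesic}\label{ends}

This section describes the laminations associated to the two ends of a path whose shadow is a quasi-geodesic. For $\xi\in\partial\ZM$ put $L_\xi=L(T_\xi)$, and let $\cE_\xi$ be the set of nontrivial point stabilizers of $T_\xi$. By (H2) and (T4), these depend only on $\xi$, and $L(T)\subset L_\xi$ for every tree $T$ representing $\xi$.

A path in $\TT$ is \emph{peripheral} for $\cE_\xi$ if it lies in the minimal subtree $\TT_E$ of some $E\in\cE_\xi$. Distinct members of $\cE_\xi$ intersect trivially, so their minimal subtrees have uniformly bounded overlaps. Hence there is $m$ such that a path of length at least $m$ is peripheral as soon as all its subsegments of length $m$ are. An element with peripheral axis is elliptic in $T_\xi$.

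A path is \emph{$k$-close} to a lamination if each of its subsegments of length at most $k$ lies on a leaf. Compactness gives the following principle.
\begin{enumerate}
\item[(P)] If all common leaves of two laminations are peripheral, then there is $k$ such that every path $k$-close to both becomes peripheral or empty after $k$ edges are removed from each finite end.
\end{enumerate}

\begin{lemma}\label{fill}
Let $B<F$ be finitely generated and elliptic in a $\Zm$-splitting $S$. Then $B$ fixes a point of $T_\xi$ or acts simplicially on its minimal subtree. Every leaf of $L_\xi$ carried by $B$ is carried by a point stabilizer of this action, and so is peripheral.
\end{lemma}
\begin{proof}
Suppose that the first assertion fails. By (T1), some finitely generated $B_0<B$ acts with dense orbits on a nondegenerate minimal subtree $Y_0\subset T_\xi$. The group $B_0$ is nonabelian, so it fixes a unique vertex $v_0$ of $S$.

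We claim that $gv_0=v_0$ whenever $Y_0\cap gY_0$ contains an arc $I$. Otherwise put $v_1=gv_0$ and $B_1=gB_0g^{-1}$. Let $C_j<B_j$ be the stabilizer of the edge of $[v_0,v_1]$ at $v_j$. By ping-pong in $S$, a nonempty alternating product of elements of $B_0- C_0$ and $B_1- C_1$ is nontrivial. The groups $C_j$ are cyclic and $T_\xi$ has trivial arc stabilizers. So we may shrink $I$ until $cI\cap I=\emptyset$ for all nontrivial $c\in C_0\cup C_1$.

By \eqref{recur}, the orbit relation of $B_j$ on $I$ has almost everywhere infinite classes. It therefore contains an aperiodic transformation $\theta_j$ preserving Lebesgue measure. Only countably many points of $I$ have nontrivial stabilizer in $F$, so $\theta_0,\theta_1$ generate an essentially free action of a free group of rank two. The orbit relation of such an action is not amenable. But it is contained in the orbit relation of a countable group of isometries of $\mathbb R\supset I$, and this group is solvable. This is a contradiction; see \cite{KM04} for these facts on equivalence relations. The claim follows.

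Call two translates of $Y_0$ equivalent if they are joined by a chain of translates in which consecutive ones share an arc. Since $T_\xi$ is mixing, the unions of the equivalence classes form a transverse covering $\cY$. By the claim, $gY_0\mapsto gv_0$ induces an equivariant map $v$ from $\cY$ to the vertices of $S$. Blow up each point $x\in T_\xi$ to the subtree of $S$ spanned by the vertices $v(Y)$ with $x\in Y$, attaching $Y$ at $v(Y)$. Then collapse all $Y\in\cY$. The result is a simplicial tree with an equivariant map to $S$ which is injective on edges. It has no global fixed point. Each of its edge stabilizers is the intersection of an edge stabilizer of $S$ with a point stabilizer of $T_\xi$, so it is trivial or maximal cyclic. Its minimal subtree is thus a $\Zm$-splitting compatible with $T_\xi$. This is impossible, as $T_\xi$ is averse.

Finally, a leaf carried by $B$ has bounded image in the minimal subtree of $B$, which is a point or a simplicial tree with trivial edge stabilizers. Its endpoints therefore lie in the boundaries of two vertex stabilizers. These coincide by (T4).
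\end{proof}

For a free factor system $\mathcal A$, a nonsimplicial very small tree in which $\mathcal A$ is elliptic is \emph{arational} relative to $\mathcal A$ if every proper relative free factor acts on its minimal subtree simplicially, with nontrivial point stabilizers in $\mathcal A$. A line not carried by $\mathcal A$ is \emph{simple} if it is a limit of axes of elements lying in proper relative free factors. Such a tree is either \emph{relatively free}, meaning that all its nontrivial point stabilizers lie in $\mathcal A$, or an \emph{arational surface tree} \cite{Hor14}.

The unique duality theorem \cite[Theorems 3$'$ and 3$''$]{GH19} states the following. Let $T$ be arational relative to $\mathcal A$, and let $\mathcal A$ be elliptic in $T'\in\cvb$. Suppose that their relative dual laminations share a leaf, and that either $T$ is relatively free or this leaf is simple. Then the observers' compactifications of $T,T'$ are equivariantly homeomorphic; in particular $T,T'$ are compatible. Note that a leaf of $L(T)$ not carried by $\mathcal A$ defines a leaf of the relative dual lamination.

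\begin{lemma}\label{dual}
If $\xi\neq\eta$ and $\cE_\xi=\cE_\eta$, then all common leaves of $L_\xi$ and $L_\eta$ are peripheral.
\end{lemma}
\begin{proof}
Let $\mathcal A$ be a maximal free factor system elliptic in $T_\xi$, and hence in $T_\eta$. By Lemma \ref{fill}, a proper relative free factor acts simplicially with trivial edge stabilizers. Its vertex stabilizers are free factors, and by maximality they belong to $\mathcal A$. So $T_\xi$ is arational relative to $\mathcal A$.

Suppose that there is a common leaf $\ell$ which is not peripheral. If $T_\xi$ is relatively free, then unique duality shows that $T_\xi,T_\eta$ are compatible, contrary to (H2).

Otherwise $T_\xi$ is dual to a minimal filling measured geodesic lamination $\lambda$ on a compact surface, to which the groups in $\mathcal A$ are attached along all boundary curves but one. Consider a point of $\partial F$ which is neither an endpoint of a lifted leaf of $\lambda$ nor in the boundary of a point stabilizer. It is separated from any other point of $\partial F$ by two lifted leaves at positive distance in $T_\xi$. By (T4), it is not an endpoint of a leaf of $L_\xi$. Since $\ell$ is not peripheral, one of its ends is therefore asymptotic to a leaf of $\lambda$. By minimality, $\lambda\subset L_\xi\cap L_\eta$.

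The leaves of $\lambda$ are limits of simple closed curves. Each such curve is disjoint from an essential arc based on the unattached boundary curve, and so lies in a proper relative free factor. Thus the leaves of $\lambda$ are simple, and unique duality gives the same contradiction.
\end{proof}

\begin{lemma}\label{approx}
Let $\xi\in\partial\ZM$, let $k\geq1$, and let $W\subset F-\{1\}$ be finite. There is a neighborhood $V$ of $\xi$ in $\ZM\cup\partial\ZM$ such that for all $g\in G$ the following holds.
\begin{enumerate}
\item If $\Upsilon g\in V$, then the axes of the elements of $g(W)$ are $k$-close to $L_\xi$.
\item If $g\xi\in V$, then the leaves of $gL_\xi$ are $k$-close to $L_\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that (1) fails for $g_i$ with $\Upsilon g_i\to\xi$. After passing to a subsequence, $g_i\TT/\lambda_i\to T$ with $\lambda_i\to\infty$. By (H1), $T$ represents $\xi$. The lengths of the elements of $g_i(W)$ in the rescaled trees tend to zero. By Lemma \ref{usc}, all limits of translates of their axes lie in $L(T)\subset L_\xi$, a contradiction.

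For (2), argue in the same way with $g_iT_\xi/\lambda_i\to T$. Here we use that every segment of a leaf of $g_iL_\xi$ lies on the axis of an element of arbitrarily small length in $g_iT_\xi$.
\end{proof}

\begin{lemma}\label{recurrent}
Let $\Omega$ be a nonempty compact shift invariant set of edge paths whose shadows are $K$-quasi-geodesics. Then some $\gamma\in\Omega$ has endpoints $\xi_\pm\in\partial\ZM$ with $\cE_{\xi_+}=\cE_{\xi_-}$, and this family is preserved by $\gamma(t)$ for infinitely many $t$.
\end{lemma}
\begin{proof}
Write $\cE_\pm=\cE_{\xi_\pm}$. The endpoints depend continuously on $\gamma$. By (H2), an element is elliptic in $T_{\xi_+}$ if and only if it is elliptic in some tree representing $\xi_+$. By (H1) and compactness, this is a closed condition on $\gamma$. Thus $(\cE_+,\cE_-)$ is a Borel function on $\Omega$, and it has countably many values by (T1). Apply Poincar\'e recurrence to an invariant probability measure on $\Omega$. We obtain $\gamma$ such that $\gamma(t)$ preserves both families for arbitrarily large positive and negative $t$.

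Let $\Lambda$ be the lamination of lines which are peripheral for $\cE_+$. By (T1) and Lemma \ref{fill}, every leaf of $\Lambda\cap L_{\xi_-}$ is peripheral for $\cE_-$. Let $E\in\cE_+$, and let $W$ consist of the elements of a basis of $E$ and their pairwise products. Take a return time $t\ll0$. The axes of $\gamma(t)(W)$ are leaves of $\Lambda$, and by Lemma \ref{approx} they are as close to $L_{\xi_-}$ as we wish. By (P), the elements of $\gamma(t)(W)$ are elliptic in $T_{\xi_-}$. By Serre's lemma, so is the group $\gamma(t)E$.

Since $\gamma(t)$ permutes the finitely many conjugacy classes in $\cE_+$, all members of $\cE_+$ are elliptic in $T_{\xi_-}$. By symmetry, $\cE_+=\cE_-$.
\end{proof}

\section{Weak proper discontinuity}\label{proper}

The implication $(1)\Rightarrow(2)$ of Theorem \ref{main} rests on the following result.

\begin{proposition}\label{finite}
For all $K,r$ there is $N$ with the following property. Let $\gamma:[0,L]\to G$ be an edge path with $L\geq N$ whose shadow is a $K$-quasi-geodesic. Then only finitely many $g\in G$ move both $\Upsilon\gamma(0)$ and $\Upsilon\gamma(L)$ by at most $r$.
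\end{proposition}

We prepare the proof with two lemmas about the tree $\TT$.

\begin{lemma}\label{three}
For every basis $y_1,\dots,y_n$ of $F$ there is a vertex $p\in\TT$ such that each $[p,y_ap]$ is a union of three segments, each contained in a fundamental domain for the axis of a conjugate of some $y_b$ or $y_by_c$.
\end{lemma}
\begin{proof}
Let $A_a$ be the axis of $y_a$. If the axes meet pairwise, take $p$ in their intersection. Otherwise let $p$ be an endpoint of the bridge between two disjoint axes. Then for each $a$, either $p\in A_a$ or $p$ lies on the bridge between $A_a$ and some $A_b$. This bridge lies in a fundamental domain for the axis of $y_ay_b$. If $q$ is the projection of $p$ to $A_a$, then $[p,y_ap]=[p,q]\cup[q,y_aq]\cup y_a[q,p]$.
\end{proof}

Fix $\xi\in\partial\ZM$. For vertices $x,y\in\TT$, let $\rho(x,y)$ be the least number of pieces into which $[x,y]$ can be cut, each piece being an edge or peripheral for $\cE_\xi$. This is an $F$-invariant metric, and it does not increase on passing to subsegments. We call $\rho(x,y)$ the $\rho$-length of $[x,y]$.

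\begin{lemma}\label{sparse}
Let $J_i$ be segments of bounded $\rho$-length which are $k_i$-close to $L_\xi$, where $k_i\to\infty$. After passing to a subsequence, $J_i$ is peripheral or empty outside two end segments of bounded length.
\end{lemma}
\begin{proof}
Cut $J_i$ into boundedly many pieces. Pass to a subsequence along which the length of each piece is bounded or tends to infinity. Consider two unbounded pieces separated only by bounded ones, and translate so that the part between them stays near the identity. Only finitely many subtrees $\TT_E$ meet a given ball, so we may assume that the two pieces lie in fixed subtrees $\TT_E,\TT_{E'}$. In the limit we obtain a leaf of $L_\xi$ joining $\partial E$ to $\partial E'$. By (T4), $E=E'$. Hence the two pieces and the part between them form one peripheral segment.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
By hyperbolicity, after increasing $r$ in terms of $K$, it suffices to consider elements which move every $\Upsilon\gamma(t)$ by at most $r$. Let $\Omega$ be the set of bi-infinite edge paths with $K$-quasi-geodesic shadow such that every finite subpath admits infinitely many such elements. This set is compact and shift invariant. If the proposition fails, it is nonempty.

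Choose $\gamma\in\Omega$ by Lemma \ref{recurrent}, with endpoints $\xi_\pm$. Write $L_\pm=L_{\xi_\pm}$ and $\cE=\cE_{\xi_+}=\cE_{\xi_-}$, and define $\rho$ using $\cE$. There are distinct $g_i\in G$ which move $\Upsilon\gamma(t)$ by at most $r$ for $|t|\leq i$. Their inverses have the same property, and $g_i\xi_\pm\to\xi_\pm$. We discard finitely many $i$ whenever necessary.

\noindent\emph{Step 1: The $g_i$ have representatives $\Phi_i$ which are uniformly bi-Lipschitz for $\rho$.}

By Lemma \ref{dual}, principle (P) applies to $L_+,L_-$. Let $k$ be its constant. A segment which is $k$-close to both laminations has $\rho$-length at most $2k+1$. The axes of elements of $E\in\cE$ lie in $L_+\cap L_-$. By Lemma \ref{approx}(2) and (P), their images under $g_i$ are peripheral. Hence $g_i$ maps each member of $\cE$ into a member of $\cE$.

Let $W$ consist of the elements $x_a$ and $x_ax_b$. By Lemma \ref{approx}(1), there is a fixed $t>0$ such that for all large $i$ the axes of $g_i\gamma(t)(W)$ are $k$-close to $L_+$, and those of $g_i\gamma(-t)(W)$ are $k$-close to $L_-$. For fixed $u\in F-\{1\}$, the conjugacy class $g_i(u)$ has length independent of $i$ in the basis $g_i\gamma(t)(x_a)$. By Lemma \ref{three}, any fundamental domain for its axis is a union of boundedly many segments which are $k$-close to $L_+$. The same holds for $L_-$. Intersecting the two decompositions shows that the fundamental domain has $\rho$-length bounded independently of $i$.

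Use this for $u\in W$, and apply Lemma \ref{three} to the basis $g_i(x_a)$. We obtain representatives $\Phi_i$ for which $\rho(1,\Phi_ix_a)$ is bounded. Let $E\in\cE$ and $1\neq e\in E$. The segment $[1,\Phi_ie]$ has bounded $\rho$-length and meets the subtree $\TT_{E'}$ with $\Phi_iE<E'$. So $\rho(1,\Phi_ie')$ is bounded uniformly over all $e'\in E$. There are finitely many conjugacy classes in $\cE$, and $E$ acts cocompactly on $\TT_E$. It follows that the $\Phi_i$ are uniformly Lipschitz for $\rho$.

In the same way, the $g_i^{-1}$ have uniformly Lipschitz representatives $\Psi_i$. The composition $\Psi_i\Phi_i$ is conjugation by some $q_i$, and it is uniformly Lipschitz. For a suitable $a$ the word $q_ix_aq_i^{-1}$ is reduced, so $\rho(1,q_i)$ is bounded. Thus the $\Phi_i^{-1}$ are uniformly Lipschitz as well. Let $C$ be a common bi-Lipschitz constant.

\noindent\emph{Step 2: Bounded cancellation.}

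Let $z\in[x,y]$, and let $p$ be the projection of $\Phi_iz$ to $[\Phi_ix,\Phi_iy]$. Both $[\Phi_ix,\Phi_iz]$ and $[\Phi_iz,\Phi_iy]$ contain $p$. So there are vertices $u\in[x,z]$ and $u'\in[z,y]$ whose images are within $\rho$-distance $C$ of $p$. Then $\rho(u,z)\leq\rho(u,u')\leq2C^2$, and hence
\begin{equation}\label{bcc}
\rho(\Phi_iz,p)\leq C_1:=2C^3+C.
\end{equation}
By passing to a limit, the same estimate holds for lines in place of $[x,y]$.

\noindent\emph{Step 3: A ray on which the $\Phi_i$ are bounded.}

By (T2) and Serre's lemma, $T_{\xi_+}$ has hyperbolic elements of arbitrarily small translation length. Their axes contain nonperipheral segments of a fixed length. Taking a limit, we find a nonperipheral leaf $\ell$ of $L_+$. By (T4), its ends do not both lie in boundaries of members of $\cE$. So $\ell$ contains a ray $(v_0,v_1,\dots)$ of infinite $\rho$-length.

Let $p_i(j)$ be the projection of $\Phi_iv_j$ to the line $\Phi_i(\ell)$. By \eqref{bcc}, we have $\rho(p_i(j),p_i(j+1))\leq C+2C_1$. Pass to a subsequence such that for each $j$ the ordinary length of $[p_i(j),p_i(j+1)]$ is bounded or tends to infinity. Call $j$ a \emph{jump} in the second case.

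Let $j,j'$ be jumps. By Lemma \ref{approx}(2), we may apply Lemma \ref{sparse} to the convex hull of the two corresponding segments. For infinitely many $i$, both segments meet a single peripheral segment. This bounds $\rho(p_i(j),p_i(j'))$, and hence $\rho(v_j,v_{j'})$, in terms of $C$ alone. As the ray has infinite $\rho$-length, there are only finitely many jumps. After removing an initial segment of the ray, we may assume that there are none. Thus
\begin{equation}\label{nojump}
\sup_i d_\TT(p_i(j),p_i(j'))<\infty\quad\text{for all }j,j'\geq0.
\end{equation}

\noindent\emph{Step 4: The contradiction.}

Put $D=C(2C_1+2)$. Cut the ray into segments of $\rho$-length $2D+1$. By Lemma \ref{sparse}, infinitely many of them contain a subsegment of uniformly bounded ordinary length and of $\rho$-length at least $D$. Hence there are a segment $w=[v_a,v_b]$ of $\rho$-length at least $D$ and elements $h_0=1,h_1,h_2,\dots$ of $F$ such that the segments $h_jw$ lie on the ray and tend to infinity. Let $H$ be the group generated by the $h_j$.

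Choose a vertex $z_i\in[\Phi_iv_a,\Phi_iv_b]$ at $\rho$-distance greater than $C_1$ from both endpoints. By \eqref{bcc}, it lies in $[p_i(a),p_i(b)]$. In the same way, $\Phi_i(h_j)z_i$ lies between the projections associated to the endpoints of $h_jw$. By \eqref{nojump}, for each $j$ the distance $d_\TT(z_i,\Phi_i(h_j)z_i)$ is bounded in $i$. So $\|\Phi_i(h)\|_\TT$ is bounded in $i$ for every $h\in H$.

Since the $g_i$ are distinct, a subsequence of $g_i^{-1}\TT/\lambda_i$ converges to a very small tree, with $\lambda_i\to\infty$. In this tree every finitely generated subgroup of $H$ fixes a point, and this point is unique if the subgroup is nonabelian. Hence $H$ fixes a point. By (T1), $H$ lies in a finitely generated group $B$ which is elliptic in a $\Zm$-splitting.

The ray passes through the points $h_jv_a\in Bv_a$, so by quasi-convexity it stays in a bounded neighborhood of $Bv_a$. A subsequence of the lines $h_j^{-1}\ell$ therefore converges to a leaf of $L_+$ which is carried by $B$ and contains $w$. This leaf is not peripheral, contrary to Lemma \ref{fill}.
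\end{proof}

\begin{proposition}\label{morse}
An edge path $\gamma$ in $G$ whose shadow is a $K$-quasi-geodesic is $M$-Morse, where $M$ depends only on $K$.
\end{proposition}
\begin{proof}
For $x\in G$ let $\pi(x)$ be a time $t$ for which $\Upsilon\gamma(t)$ is closest to $\Upsilon x$. By hyperbolicity there is $c=c(K)\geq1$ such that $\Upsilon$ and $\pi$ are $c$-Lipschitz, $|\pi(\gamma(t))-t|\leq c$, and $|\pi(x)-\pi(y)|\leq c$ whenever $d(\Upsilon x,\Upsilon y)\leq d(\Upsilon x,\Upsilon\gamma)-c$.

We claim that for every $\epsilon>0$ there are $B,D$, depending only on $K,\epsilon$, such that
\begin{equation}\label{contract}
d(x,\gamma)>D,\quad d(x,y)\leq B\quad\Longrightarrow\quad|\pi(x)-\pi(y)|\leq\epsilon B.
\end{equation}
Choose an integer $m\geq2c/\epsilon$, put $r=cm+c$, and let $N$ be given by Proposition \ref{finite} for $K,2r$. Choose $B$ with $\epsilon B/2\geq N+4c$. Let $z,z'$ be the first and last vertices on a geodesic from $x$ to $y$ whose shadows are $r$-close to $\Upsilon\gamma$. Outside the part between $z$ and $z'$, the map $\pi$ changes by at most $c$ in $m$ steps. So $|\pi(x)-\pi(y)|\leq\epsilon B$, unless $z,z'$ exist and $|\pi(z)-\pi(z')|\geq N$.

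In that case translate so that $\gamma(\pi(z))=1$. There are finitely many possibilities for the subpath of $\gamma$ between $\pi(z)$ and $\pi(z')$, and for the element $z^{-1}z'$. If two choices $z_1,z_2$ of $z$ have the same data, then $z_2z_1^{-1}$ moves the shadows of both endpoints of the subpath by at most $2r$. By Proposition \ref{finite}, there are only finitely many possibilities for $z$. This bounds $d(x,\gamma)$ and proves the claim.

Now consider a quasi-geodesic with endpoints on $\gamma$. We may replace it by an edge path each of whose subpaths, from $x$ to $y$ say, has length at most $Cd(x,y)+C$. Use \eqref{contract} with $\epsilon=1/2C$. Consider a maximal subpath outside the $D$-neighborhood of $\gamma$, with length $\ell$ and endpoints $x,y$. Then
\[d(x,y)\leq|\pi(x)-\pi(y)|+A\leq\epsilon(\ell+B)+A,\]
where $A$ depends only on $c,D$. Hence $\ell\leq B+2CA+2C$.
\end{proof}

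Any quasi-geodesic in $G$ can be interpolated by an edge path. So Proposition \ref{morse} completes the proof of Theorem \ref{main}.

\section{Stable subgroups}\label{groups}

\begin{proof}[Proof of Theorem \ref{subgroups}]
Part (1) is Theorem \ref{main} applied to the geodesics of $\Gamma$. If $\Gamma$ is convex cocompact, then it is stable by (1) and \eqref{chain}. Its elements of infinite order are loxodromic on $\FF$, and hence fully irreducible.

Conversely, suppose that $\Gamma$ is stable and that its elements of infinite order are fully irreducible, but that it is not convex cocompact. We may assume that the generators of $G$ include generators of $\Gamma$. By (1) and Lemma \ref{progress}, there are arbitrarily long geodesics in $\Gamma$ whose shadows in $\FF$ have diameter at most a fixed $R$. The bi-infinite geodesics of $\Gamma$ through the identity with this property therefore form a set $\Omega$ as in Lemma \ref{recurrent}. We obtain $\gamma\in\Omega$, with forward endpoint $\xi$, such that the stabilizer of $\cE_\xi$ in $\Gamma$ is infinite.

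Let $T$ be a projective accumulation point of $\gamma(t)\TT$ as $t\to\infty$. It represents $\xi$. It is not arational, since the shadow of $\gamma$ in $\FF$ is bounded \cite{BR15,Ham12}. So some proper free factor $B$ contains nontrivial elements of arbitrarily small length in $T$. Thus $B$ carries a leaf of $L(T)\subset L_\xi$. By Lemma \ref{fill}, $B$ fixes a point of $T_\xi$, or acts simplicially with trivial edge stabilizers and some nontrivial vertex stabilizer. In both cases a nontrivial proper free factor is elliptic in $T_\xi$.

The set of such free factors is bounded in $\FF$ \cite[Section 5]{BR15}, and it is determined by $\cE_\xi$. So the stabilizer of $\cE_\xi$ in $\Gamma$ has bounded orbits in $\FF$. Since $G$ is virtually torsion free, this stabilizer contains an element of infinite order. That element is fully irreducible, hence loxodromic on $\FF$ \cite{BF14}, a contradiction.
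\end{proof}

\begin{proof}[Proof of Theorem \ref{wpd}]
The assertion about Morse elements is Theorem \ref{subgroups}(1) for cyclic groups. The WPD property on $\ZM$ follows from Proposition \ref{finite}, applied to a periodic edge path through the powers of the element.

Let $\phi$ be loxodromic on $\FZ$, and hence on $\ZM$, and fix a vertex $o\in\ZM$. Suppose that $g$ moves $o$ and $\phi^{3N}o$ by at most $r$ in $\FZ$. Consider a geodesic quadrilateral in $\ZM$ with vertices $o$, $\phi^{3N}o$, $g\phi^{3N}o$, $go$. The sides $[o,go]$ and $[\phi^{3N}o,g\phi^{3N}o]$ have images in $\FZ$ of diameter bounded in terms of $r$. For large $N$ they are therefore far from $\phi^jo$, for $j\in\{N,2N\}$. By hyperbolicity, $\phi^jo$ is uniformly close in $\ZM$ to some $g\phi^{j'}o$ with $0\leq j'\leq3N$. Comparing distances from $o$ and $go$ in $\FZ$ bounds $|j-j'|$ in terms of $r$ and $\phi$. So $g$ moves $\phi^No$ and $\phi^{2N}o$ in $\ZM$ by an amount independent of $N$. For large $N$ there are only finitely many such $g$.
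\end{proof}

\section{Examples}\label{examples}

The two examples below show that $\ZM$ cannot be replaced by $\FF$ or by $\FZ$ in Theorem \ref{main}.

\subsection{Reducible Morse elements}

Let $\Sigma$ be a compact orientable surface of positive genus with two boundary components. Let $\phi$ be a pseudo-Anosov mapping class of $\Sigma$ fixing the boundary, and put $F=\pi_1(\Sigma)$. The boundary curves are primitive, so $\phi$ is reducible in $\Out(F)$.

As $k\to\pm\infty$, the trees $\phi^k\TT$ converge projectively to the trees $T_\pm$ dual to the two invariant measured laminations. These trees are mixing, and each has no transverse covering with more than one member. If $T_\pm$ were compatible with a $\Zm$-splitting $S$, the covering $\cY_S$ would show that $F$ fixes a vertex of $S$. So $T_\pm$ are averse by (H3). They represent distinct points by (H2), since their dual laminations differ. By (H1), $\phi$ is loxodromic on $\ZM$. Thus $\langle\phi\rangle$ is stable but not convex cocompact.

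\subsection{Adjoining a root}

Let $a\in\pi_1(\Sigma)$ represent a boundary curve, and put $F=\pi_1(\Sigma)*_{a=w^2}\langle w\rangle$. This group is free because $a$ is primitive. Represent $\phi$ by an automorphism fixing $a$, and extend it by $w\mapsto w$.

The two limit trees are now transversely covered by copies of $T_\pm$, and they are again mixing. If one of them were compatible with a $\Zm$-splitting, then $\pi_1(\Sigma)$ would fix a vertex of this splitting. Vertex groups of $\Zm$-splittings are closed under taking roots, so $w$ would fix the same vertex, which is impossible. As before, the extension of $\phi$ is loxodromic on $\ZM$ and hence Morse. However, it fixes the vertex of $\FZ$ given by the amalgam.

\end{document}
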